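\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\jj}{\mathfrak j}
\newcommand{\rr}{\mathfrak r}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{BiLipschitz embeddings into $L^1$ of Lie groups with dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
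We determine which metric Lie groups with a one-parameter group of dilating
automorphisms embed biLipschitzly into $L^1$.

First, we prove that an embedding exists exactly when the ideals generated by
the hyperplanes of the first layer have trivial intersection. In particular, the
first Heisenberg group embeds for every homogeneous distance outside the Carnot
class, while some groups with Abelian first layer do not embed.

Second, we show that in every finitely generated group of polynomial growth that
is not virtually Abelian the ball of radius $R$ has $L^1$-distortion at least a
multiple of $(\log R/\log\log R)^{1/4}$. The exponent is optimal.
Third, we prove that Lipschitz maps from any Carnot group to $L^1$ are
metrically differentiable almost everywhere, with differentials that factor
through the Abelianization.

Finally, we determine which groups with dilations embed into Euclidean spaces.
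\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lie groups with a left-invariant distance that is rescaled by a one-parameter
group of automorphisms are the model spaces of analysis on metric spaces.
Finite-dimensional normed spaces and their snowflakes, Carnot groups, and the
homogeneous groups of Folland and Stein \cite{FS} all belong to this class.
Le Donne and Nicolussi Golo \cite{LN} found the exact condition for such a
distance to exist. They also proved that the class contains, up to isometry,
every locally compact metric space with a transitive isometry group and
dilations of all factors. BiLipschitz maps between its members are studied in
\cite{KLN}.

A basic question about a model space is which Banach spaces contain a
biLipschitz copy of it. Two parts of the class are understood. Snowflakes embed
into Euclidean spaces by Assouad's theorem \cite{As}. Non-Abelian Carnot groups
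embed into no space with the Radon--Nikodym property \cite{Pa,Se,CK06,LeeN}.
The target $L^1$ is harder, because Lipschitz curves in $L^1$ can be nowhere
differentiable. Cheeger and Kleiner \cite{CK10a,CK10b} proved that the
Heisenberg group does not embed into $L^1$. Eriksson-Bique, Gartland, Le Donne,
Naples and Nicolussi Golo \cite{EGLNN} extended this to all non-Abelian Carnot
groups by an iterated blow-up. Here we answer the question for the whole class.

\bigskip

Let $G$ be a Lie group with Lie algebra $\g$. Let $A$ be a derivation of $\g$
such that the maps $\lambda^A$, $\lambda>0$, are the differentials of a
one-parameter group of automorphisms $\delta_\lambda$ of $G$. As in \cite{LN},
a left-invariant distance $d$ is \emph{$A$-homogeneous} if
$d(\delta_\lambda x,\delta_\lambda y)=\lambda d(x,y)$ for all $x,y,\lambda$.
The \emph{layer} $V_t\subset\g$ is the real part of the sum of the generalized
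eigenspaces of $A$ whose eigenvalues have real part $t$. If $d$ exists, then
$\g=\bigoplus_{t\ge1}V_t$. The first layer $V_1$ may be trivial, and it need not
generate $\g$.

We write $\langle W\rangle$ for the ideal of $\g$ generated by a subspace $W$,
and we define
\[
\rr:=\bigcap\big\{\langle W\rangle : W\text{ is a linear hyperplane of }V_1\big\},
\]
with $\rr:=\{0\}$ if $V_1=\{0\}$. Throughout, $L^1=L^1[0,1]$ and embeddings are
biLipschitz unless we say otherwise. Our first result says that $\rr$ is the only
obstruction. Its proof is in Section~\ref{sec:class}.

\begin{theorem}\label{thm:class}
For an $A$-homogeneous distance $d$ on a Lie group $G$, the following conditions
are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $(G,d)$ embeds into $L^1$;
\item some subset of positive Haar measure embeds into $L^1$;
\item some $A$-homogeneous distance on $G$ embeds isometrically into $L^1$;
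\item $\rr=\{0\}$.
\end{enumerate}
\end{theorem}

In a Carnot group $\rr=[\g,\g]$, so Theorem~\ref{thm:class} contains the
nonembedding theorems of \cite{CK10a,EGLNN}. Outside the Carnot class it shows
two new phenomena. Every group with $\dim V_1=1$ embeds into $L^1$, whatever its
step. On the other hand, a group can fail to embed although $V_1$ generates an
Abelian subgroup. See Section~\ref{sec:examples}.

Our proof of nonembeddability is quantitative. Let $c_1(M)$ be the infimum of
the distortions of the embeddings of a metric space $M$ into $L^1$. Cheeger,
Kleiner and Naor \cite{CKN} obtained the first rate for balls of radius $R$ in
the discrete Heisenberg group. Naor and Young found the exact orders:
$(\log R)^{1/4}$ in dimension three \cite{NY22} and $(\log R)^{1/2}$ in higher
dimensions \cite{NY18}. For general nilpotent groups, rates are known for
uniformly convex targets \cite{Ry}. For $L^1$ the result of \cite{EGLNN} is
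qualitative, and we know of no earlier rate that covers all nilpotent groups.
We prove the following bound in Section~\ref{sec:dist}.

\begin{theorem}\label{thm:dist}
Let $M$ be a metric space quasi-isometric to a non-Abelian simply connected
nilpotent Lie group, and let $o\in M$. There is $c>0$ such that, for all large
$R$,
\[
c_1\big(B_M(o,R)\big)\ \ge\ c\left(\frac{\log R}{\log\log R}\right)^{1/4}.
\]
In particular, this holds in every finitely generated group of polynomial growth
that is not virtually Abelian.
\end{theorem}

By \cite{NY22}, the exponent $1/4$ cannot be raised. We have not been able to
remove the factor $\log\log R$, so for the Heisenberg groups themselves the
bounds of Naor and Young remain stronger than ours.

The same idea gives a differentiation theorem that needs no iterated blow-ups.
For the Heisenberg group it is due to Cheeger and Kleiner \cite{CK10a,CK10b}.
The proof is in Section~\ref{sec:diff}.

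\begin{theorem}\label{thm:diff}
Let $G$ be a Carnot group, let $\pi:G\to V_1$ be its Abelianization, and let
$f:G\to L^1$ be Lipschitz. For almost every $x\in G$ there is a seminorm
$|\cdot|_x$ on $V_1$ such that
\[
\lim_{r\to0}\frac{\|f(x\delta_rp)-f(x\delta_rq)\|_{L^1}}{r}=|\pi(p)-\pi(q)|_x
\qquad\forall p,q\in G.
\]
\end{theorem}

These negative results share one mechanism. Averaging the horizontal gradient of
a real function over larger and larger balls can only reduce its total length.
Hence, at most scales and on most balls, a local average of the gradient points
in nearly one direction $\nu$. The function is then nearly constant along
$\nu^\perp$. Whatever $\nu$ is, an element of $\exp\rr$ can be reached by
boundedly many moves, each of which is either short or along $\nu^\perp$. The
path depends on the function, which is allowed because the norm of $L^1$ is a sum
over coordinates.

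Several ingredients are borrowed. The loss of length is De Giorgi's excess.
Finding a good scale from a telescoping sum is the usual scheme of quantitative
differentiation, as in \cite{CKN}. Long thin commutators were used for uniformly
convex targets in \cite{ANT}. Passing from invariant directions to their brackets
is an idea of \cite{AKL}.

The embeddings in Theorem~\ref{thm:class} come from a criterion for general
metric spaces, which we prove in Section~\ref{sec:slab}.

\begin{theorem}\label{thm:slab}
Let $(M,d)$ be a separable metric space, $\pi:M\to\R$ a $1$-Lipschitz function,
$a>1$ and $C_0\ge1$. Suppose that for every compact interval $I$ of length $r>0$
there are random variables $\xi_I(x)\in[-1,1]$ of mean zero, indexed by
$x\in\pi^{-1}(I)$, such that
\begin{enumerate}[label=(\alph*)]
\item $\E|\xi_I(x)-\xi_I(y)|\le C_0\,(d(x,y)/r)^a$ for all $x,y$;
\item $\E|\xi_I(x)-\xi_I(y)|\ge 1/C_0$ whenever $d(x,y)\ge C_0r$.
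\end{enumerate}
Then $M$ embeds into $L^1$, with distortion depending only on $a$ and $C_0$.
\end{theorem}

If the $r$-components of $\pi^{-1}(I)$ have diameter at most a multiple of $r$,
one can take independent signs on them. Theorem~\ref{thm:slab} thus extends the
embedding theorem of Cheeger and Kleiner for Lipschitz light maps \cite{CK13}.
It also uses Assouad's bump functions. Perturbing cuts along horizontal lines
appears in \cite{NY22}, where it yields embeddable distances without dilations on
the discrete Heisenberg group.

For comparison, we also classify the groups that embed into Euclidean spaces.
This is much easier, and the necessity part is a case of the splitting phenomenon
studied in \cite{DE}. See Section~\ref{sec:rnp} for the proof.

\begin{theorem}\label{thm:rnp}
For an $A$-homogeneous distance $d$ on $G$, the following conditions are
equivalent:
\begin{enumerate}[label=(\roman*)]
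\item $(G,d)$ embeds into a Euclidean space;
\item $(G,d)$ embeds into a Banach space with the Radon--Nikodym property;
\item $V_1$ is central in $\g$.
\end{enumerate}
\end{theorem}

By \cite[Theorem~1.6]{LN}, if a space with a doubling measure has unique tangents
almost everywhere, then almost all of them are Lie groups with $A$-homogeneous
distances. This gives an infinitesimal obstruction for such spaces.

\begin{corollary}\label{cor:tan}
Let $M$ be a metric space with a doubling measure and with a unique tangent at
almost every point. If $M$ embeds into $L^1$, then almost every tangent satisfies
$\rr=\{0\}$.
\end{corollary}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and shows how elements of $\exp\rr$ are
written as words. Section~\ref{sec:osc} proves the main estimate.
Section~\ref{sec:slab} proves Theorem~\ref{thm:slab}, and
Section~\ref{sec:examples} gives examples. The proof of Theorem~\ref{thm:class}
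is completed in Section~\ref{sec:class}. The remaining statements are proved in
Section~\ref{sec:rest}.

\section{Metric and algebraic preliminaries}\label{sec:prelim}

\subsection{Homogeneous distances}
We use the following facts from \cite{LN}; see Theorems~1.1 and~1.2,
Corollary~2.6, and Lemmas~4.8 and~6.1 there.

\begin{theorem}[Le Donne--Nicolussi Golo]\label{thm:LN}
An $A$-homogeneous distance on $G$ exists if and only if $G$ is connected and
simply connected, $V_t=\{0\}$ for $t<1$, and $A|_{V_1}$ is diagonalizable over
$\mathbb C$. In that case $G$ is nilpotent and every such distance induces the
manifold topology. Any two of them are biLipschitz equivalent. They are also
biLipschitz equivalent to an $A'$-homogeneous distance, where $A'$ has real
spectrum and the same layers as $A$.
\end{theorem}

We also use that embeddability into $L^1$ is finitely determined.

\begin{lemma}\label{lem:finite}
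A separable metric space embeds into $L^1$ with distortion at most $D$ if all its
finite subsets do.
\end{lemma}

This holds because ultraproducts of $L^1$-spaces are $L^1$-spaces \cite{He}, and
their separable subspaces embed isometrically into $L^1[0,1]$.

By Theorem~\ref{thm:LN} we may assume that $A$ has real spectrum, and we do so
unless stated otherwise. Then $A$ is the identity on $V_1$, and
$\delta_\lambda\exp v=\exp(\lambda v)$ for $v\in V_1$. We set $\|x\|=d(e,x)$. We
write $B(x,r)$ for closed balls, which are compact, and $B(r)=B(e,r)$. The Haar
measure is bi-invariant, and $\vol B(r)=r^Q\vol B(1)$ with
$Q=\operatorname{tr}A$. We fix a scalar product on $\g$ with norm $|\cdot|$. The
letter $C$ denotes constants that may change from line to line.

The subspace $\n=\bigoplus_{t>1}V_t$ is an ideal containing $[\g,\g]$. Fix $a>1$
smaller than all eigenvalues of $A|_\n$, and $\theta\in(0,1)$ with $1/\theta$
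larger than all eigenvalues of $A$. For $\lambda\le1$, the operators $\lambda^A$,
$\lambda^A|_\n$ and $\lambda^{-A}$ have norms at most $C\lambda$, $C\lambda^a$
and $C\lambda^{-1/\theta}$. Hence, for $x$ in a fixed bounded set,
\begin{equation}\label{eq:log}
C^{-1}\|x\|^{1/\theta}\le|\log x|\le C\|x\|,
\qquad |\log x|\le C\|x\|^a\ \text{ if }x\in\exp\n .
\end{equation}
Since $\Ad$ is bounded on $B(1)$, we get $\|pyp^{-1}\|\le C\|y\|^\theta$ for
$p,y\in B(1)$. After a dilation,
\begin{equation}\label{eq:conj}
\|pyp^{-1}\|\le CL\|y\|^\theta\qquad\text{if }L\ge1,\ p\in B(L),\ y\in B(1).
\end{equation}

Fix a smooth $\psi:G\to[0,1]$ that equals $1$ on $B(1)$ and vanishes outside
$B(2)$. Fix a maximal $1$-separated set $\mathcal N\subset G$, and put
$\psi_p(x)=\psi(p^{-1}x)$ for $p\in\mathcal N$. At each point at least one
$\psi_p$ equals $1$, and at most $\kappa$ of them are nonzero, for some constant
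$\kappa$. Moreover,
\begin{equation}\label{eq:bump}
|\psi_p(xy)-\psi_p(x)|\le C|\log y| .
\end{equation}
By \eqref{eq:log}, the functions $\psi_p$ are uniformly Lipschitz for $d$.

\subsection{Averages over balls}
For a scalar or vector function $h$ on $G$ and $E\subset G$, we write
$\|h\|_E=\int_E|h|$. We define
\[
R_yh(x)=h(xy),\qquad M_sh=\frac1{\vol B(s)}\int_{B(s)}R_yh\dd y .
\]
Then $R_pR_q=R_{pq}$, and $M_sh(x)$ is the average of $h$ over $B(x,s)$. Since
$B(s)q\subset B(s+\|q\|)$, the uniform probability measures on $B(s)$ and $B(s)q$
differ by at most $C\|q\|/s$ in total variation. Therefore
\begin{equation}\label{eq:shift}
M_sR_q-M_s=\int R_y\dd\mu(y)\quad\text{for a signed measure with }
|\mu|(G)\le C\|q\|/s .
\end{equation}
If a signed measure $\mu$ is supported in $B(t)$, then
\begin{equation}\label{eq:local}
\Big\|\int R_yh\dd\mu(y)\Big\|_{B(c,S)}\le|\mu|(G)\,\|h\|_{B(c,S+t)} .
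\end{equation}

The \emph{horizontal gradient} $\nabla u:G\to V_1$ of a smooth function is defined
by $\langle\nabla u(x),v\rangle=\frac{\mathrm d}{\mathrm dt}\big|_{t=0}u(x\exp tv)$
for $v\in V_1$.

Let $\xi,\nu,w\in V_1$ with $|\nu|=1$, $w\perp\nu$ and $|w|\le T$. Then
\[
\langle\xi,w\rangle^2\le T^2\big(|\xi|^2-\langle\xi,\nu\rangle^2\big)
\le2T^2|\xi|\big(|\xi|-\langle\xi,\nu\rangle\big).
\]
Hence, for every $\eta>0$,
\begin{equation}\label{eq:excess}
|\langle\xi,w\rangle|\le\eta|\xi|+\frac{T^2}{\eta}\big(|\xi|-\langle\xi,\nu\rangle\big).
\end{equation}

\subsection{Ideals and words}
In this subsection $V_1\ne\{0\}$.

\begin{definition}
Let $m\in\mathbb N$ and $0<\eta\le1\le T$. An element $z\in G$ is
\emph{$(m,\eta,T)$-decomposable} if, for every hyperplane $W\subset V_1$, it is a
product of at most $m$ letters of the following two kinds. A \emph{short} letter
is an element of $B(\eta)$. A \emph{tangent} letter is an element $\exp w$ with
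$w\in W$ and $|w|\le T$.
\end{definition}

In the next two lemmas it is essential that $m$ does not depend on $\eta$.

\begin{lemma}\label{lem:words}
There is $m$ such that, for all $z\in\exp\rr$ and $\eta\in(0,1]$, the element $z$
is $(m,\eta,T)$-decomposable for some $T$.
\end{lemma}

\begin{proof}
Fix a hyperplane $W$. Define the ideals $\jj_0=\langle W\rangle$ and
$\jj_{s+1}=[\g,\jj_s]$. They vanish for $s\ge\dim\g$. Modulo $\jj_{s+1}$, the
space $\jj_s$ is spanned by the brackets
\begin{equation}\label{eq:bracket}
[Y_s,[\dots,[Y_1,w]\dots]],\qquad Y_i\in\g,\ w\in W .
\end{equation}
By multilinearity we can absorb scalars into $w$. We can also enlarge $w$ so that
all $\exp Y_i$ belong to $B(\eta)$.

For $Z,Z'\in\jj_s$ and $Y\in\g$, the Baker--Campbell--Hausdorff formula gives
\[
\log(e^Ze^{Z'})\in Z+Z'+\jj_{s+1},\qquad
\log(e^Ye^Ze^{-Y}e^{-Z})\in[Y,Z]+\jj_{s+2}.
\]
By induction, the iterated group commutator of $e^{Y_s},\dots,e^{Y_1},e^w$ has
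logarithm equal to \eqref{eq:bracket} modulo $\jj_{s+1}$. It is a word with at
most $3\cdot2^s$ letters. Thus each element of $\exp\jj_s$ is a product of at most
$\dim\g$ such commutators and an element of $\exp\jj_{s+1}$. Consequently
$z\in\exp\jj_0$ is a product of at most $m_0$ elements of $B(\eta)\cup\exp W$,
where $m_0$ depends only on $\dim\g$.

If $W'$ is close enough to $W$, each letter $\exp w$ of this word equals
$\exp(w')\,y$, where $w'$ is the orthogonal projection of $w$ to $W'$ and
$y\in B(\eta)$. The set of hyperplanes is compact, so one value of $T$ works for
all of them, with $m=2m_0$.
\end{proof}

\begin{lemma}\label{lem:free}
Let $G$ be a free nilpotent Lie group of step at least two on generators $X,Y$.
Give it the Carnot distance for which $X,Y$ are orthonormal. There is $m$ such
that $z=\exp[X,Y]$ is $(m,\eta,1/\eta)$-decomposable for every $\eta\in(0,1]$.
\end{lemma}

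\begin{proof}
The subgroups $\exp(\R X)$ and $\exp(\R Y)$ generate $G$. So we can write $z$ as a
product of $m$ elements of the form $\exp(tX)$ or $\exp(tY)$ with $|t|\le1$. Given
a line $W\subset V_1$, choose an orthonormal basis $v,w$ of $V_1$ with $w\in W$
and $[v,w]=[X,Y]$. Since $G$ is free, the map $X\mapsto\eta v$, $Y\mapsto w/\eta$
extends to an automorphism. This automorphism fixes $z$ and turns our word into
one of the required form.
\end{proof}

\section{Oscillation along decomposable elements}\label{sec:osc}

In this section $V_1\neq\{0\}$ and $z$ is $(m,\eta,T)$-decomposable. All
constants depend only on $G$, $A$, $d$, $m$ and the choices made in
Section~\ref{sec:prelim}. They do not depend on $z$, $\eta$ or $T$. We prove the
following statement in four steps.

\begin{proposition}\label{prop:main}
There are constants $C_1,C$ with the following property. Set
\[
K=(C_1T/\eta)^{4/\theta^2},\qquad n=\lceil T^2/\eta^2\rceil,\qquad\rho=K^{2n+1}.
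\]
Suppose that $f:B(\rho)\to L^1$ satisfies $\|f(x)-f(y)\|_{L^1}\le d(x,y)+1$ for
all $x,y$. Then there are $r\ge K$ and $x$ such that
$x,\,x\delta_rz\in B(\rho)$ and
\[
\|f(x\delta_rz)-f(x)\|_{L^1}\le C\eta r .
\]
\end{proposition}

We first choose $C_1$. There is $L$, with $1\le L\le CT$, that bounds the norm of
every partial product of a word for $z$. We take it large enough that this remains
true when a final tangent letter $\exp w$ is replaced by $\exp tw$ with
$t\in[0,1]$. Put $s=K^{-\theta/2}$, so that $s\le s^\theta=(\eta/C_1T)^2$ and
$K^{-\theta}=s^2$. By \eqref{eq:conj}, we can take $C_1\ge1$ so large that
\begin{gather}
K\ge8(L+2),\qquad s\le\eta,\qquad\|z^{-1}yz\|\le\eta\quad\forall y\in B(s),
\label{eq:par1}\\
T\|pyp^{-1}\|\le\eta s\qquad\forall p\in B(L),\ \forall y\in B(1/K).
\label{eq:par2}
\end{gather}

In the first three steps $u\in C_c^\infty(G)$ is real valued. We define
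\[
\Lambda_tu(x)=\frac1{\vol B(t)}\int_{B(t)}|u(xy)-u(x)|\dd y,\qquad
\Lambda=\Lambda_{2\eta}u,\qquad g=M_{1/K}\nabla u .
\]

\subsection{First Step: Short letters}

\begin{lemma}\label{lem:short}
For $y\in B(\eta)$ we have $|R_yu-u|\le2^Q(\Lambda+R_y\Lambda)$. Moreover,
\[
\|M_s(R_zu-u)-(R_zu-u)\|_G\le C\|\Lambda\|_G .
\]
\end{lemma}

\begin{proof}
Average the inequality
\[
|u(xy)-u(x)|\le|u(xy')-u(x)|+|u(xy\cdot y^{-1}y')-u(xy)|
\]
over $y'\in B(\eta)$. Both $y'$ and $y^{-1}y'$ range over subsets of $B(2\eta)$ of
relative measure $2^{-Q}$. This gives the first claim. In particular
$\|R_yu-u\|_G\le C\|\Lambda\|_G$ for $y\in B(\eta)$.

The function in the second claim is the average over $y\in B(s)$ of
\[
R_z(R_{z^{-1}yz}u-u)-(R_yu-u).
\]
We conclude by \eqref{eq:par1}.
\end{proof}

\subsection{Second Step: Tangent letters}
For $c\in G$ define
\[
\beta(c)=\eta M_K|\nabla u|(c)+\eta M_K|g|(c)
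+\frac{T^2}\eta\Big(M_K|g|(c)-|M_Kg(c)|\Big).
\]
All three terms are nonnegative.

\begin{lemma}\label{lem:tangent}
Let $c\in G$, and let $\nu\in V_1$ be a unit vector with
$M_Kg(c)=|M_Kg(c)|\,\nu$. If $w\in V_1$, $w\perp\nu$, $|w|\le T$ and $p\in B(L)$,
then
\[
\|M_sR_p\langle\nabla u,w\rangle\|_{B(c,K/2)}\le C\vol B(K)\,\beta(c).
\]
\end{lemma}

\begin{proof}
We first replace $\nabla u$ with $g$. The operator $M_sR_pM_{1/K}-M_sR_p$ is the
average over $y\in B(1/K)$ of
\[
M_sR_{py}-M_sR_p=(M_sR_{pyp^{-1}}-M_s)R_p .
\]
The left side is integration against a signed measure supported in $B(L+2)$. By
\eqref{eq:shift} and \eqref{eq:par2}, this measure has total variation at most
$C\eta/T$. Since $K/2\ge L+2$, inequality \eqref{eq:local} gives
\[
\|M_sR_p\langle\nabla u,w\rangle\|_{B(c,K/2)}
\le\|\langle g,w\rangle\|_{B(c,K)}+C\eta\|\nabla u\|_{B(c,K)} .
\]
Now integrate \eqref{eq:excess} with $\xi=g(x)$ over $x\in B(c,K)$. By the choice
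of $\nu$, the average of $\langle g,\nu\rangle$ over this ball is $|M_Kg(c)|$. The
claim follows.
\end{proof}

\subsection{Third Step: Summing over centers and scales}

\begin{lemma}\label{lem:one}
We have
\[
\|R_zu-u\|_G\le C\Big(\|\Lambda\|_G+\eta\|\nabla u\|_G
+\frac{T^2}\eta\big(\|g\|_G-\|M_Kg\|_G\big)\Big).
\]
\end{lemma}

\begin{proof}
Fix $c\in G$ and take $\nu$ as in Lemma~\ref{lem:tangent}. Choose a word
$z=y_1\cdots y_{m'}$, with $m'\le m$, for the hyperplane $\nu^\perp$. With
$p_k=y_1\cdots y_{k-1}$ we have
\[
M_s(R_zu-u)=\sum_kM_sR_{p_k}(R_{y_k}u-u).
\]
If $y_k$ is short, Lemma~\ref{lem:short} and \eqref{eq:local} bound the norm of
the $k$-th term on $B(c,K/2)$ by $C\|\Lambda\|_{B(c,K)}$. If $y_k=\exp w$ is
tangent, the $k$-th term equals
\[
\int_0^1M_sR_{p_k\exp tw}\langle\nabla u,w\rangle\dd t,
\]
and Lemma~\ref{lem:tangent} applies. Dividing by $\vol B(K/2)$, we obtain
\[
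M_{K/2}\big|M_s(R_zu-u)\big|(c)\le C\big(M_K\Lambda(c)+\beta(c)\big).
\]
Neither side depends on the word. We integrate over $c\in G$, using that averages
preserve integrals and that $\|g\|_G\le\|\nabla u\|_G$. The second claim of
Lemma~\ref{lem:short} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:many}
With $r_j=K^{2j}$ we have
\[
\frac1n\sum_{j=1}^n\frac{\|R_{\delta_{r_j}z}u-u\|_G}{r_j}
\le C\Big(\eta\|\nabla u\|_G+\frac1n\sum_{j=1}^n\frac{\|\Lambda_{2\eta r_j}u\|_G}{r_j}\Big).
\]
\end{lemma}

\begin{proof}
Set $g_j=M_{r_j/K}\nabla u$ and $D_j=\|g_j\|_G-\|M_{Kr_j}g_j\|_G$.
Lemma~\ref{lem:one}, applied to $u\circ\delta_{r_j}$, gives
\[
\frac{\|R_{\delta_{r_j}z}u-u\|_G}{r_j}
\le C\Big(\frac{\|\Lambda_{2\eta r_j}u\|_G}{r_j}+\eta\|\nabla u\|_G+\frac{T^2}\eta D_j\Big).
\]
Since $Kr_j=r_{j+1}/K$, we have $M_{Kr_j}\nabla u=g_{j+1}$. By \eqref{eq:shift},
\[
\|M_{Kr_j}g_j-g_{j+1}\|_G\le CK^{-2}\|\nabla u\|_G .
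\]
So the sum of the $D_j$ telescopes up to small errors:
\[
\sum_{j=1}^nD_j\le\|g_1\|_G+CnK^{-2}\|\nabla u\|_G\le C\|\nabla u\|_G ,
\]
where we used $n\le2K^2$. Finally, $T^2/(\eta n)\le\eta$.
\end{proof}

\subsection{Fourth Step: Proof of Proposition~\ref{prop:main}}
We may assume $f(e)=0$. Let $\chi(p)=\max\{0,\min\{1,2-2\|p\|/\rho\}\}$. For
$p\in\mathcal N$ put $\tilde f(p)=\chi(p)f(p)$, which is read as zero outside
$B(\rho)$. Since $\mathcal N$ is $1$-separated and $\|f\|_{L^1}\le\rho+1$, the map
$\tilde f$ is $C$-Lipschitz on $\mathcal N$. Define
\[
F(x)=\frac{\sum_p\psi_p(x)\tilde f(p)}{\sum_p\psi_p(x)} .
\]
The functions $\psi_p$ are uniformly Lipschitz and have bounded overlap. Hence $F$
is $C$-Lipschitz. It is supported in $B(\rho+2)$, and $\|F-f\|_{L^1}\le C$ on
$B(\rho/4)$.

Only finitely many $\tilde f(p)$ are nonzero. So the functions
$u_\omega(x)=F(x)(\omega)$, $\omega\in[0,1]$, belong to $C_c^\infty(G)$ and are
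jointly measurable. The Lipschitz bound and Fubini's theorem give
\[
\int_0^1\|\nabla u_\omega\|_G\dd\omega\le C\rho^Q,\qquad
\int_0^1\|\Lambda_tu_\omega\|_G\dd\omega\le Ct\rho^Q\quad\text{for }t\le\rho .
\]
We integrate Lemma~\ref{lem:many} over $\omega$. It follows that, for one of the
scales $r=r_j$,
\[
\int_G\|F(x\delta_rz)-F(x)\|_{L^1}\dd x\le C\eta r\rho^Q .
\]
Thus the integrand is at most $C\eta r$ at some $x\in B(\rho/8)$. Since
$\|\delta_rz\|\le L\rho/K\le\rho/8$, both $x$ and $x\delta_rz$ lie in $B(\rho/4)$.
Replacing $F$ with $f$ costs an additive constant. This constant is absorbed,
because $\eta r\ge\eta K\ge1$. \qed

\section{Embeddings built from slabs}\label{sec:slab}

Here we prove Theorem~\ref{thm:slab}. We move the height $\pi(x)$ by a sequence of
random maps of the line, going from fine scales to coarse ones. These maps are
monotone and have no drift, so they preserve differences of heights in $L^1$.

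\subsection{Construction}
For $j,k\in\Z$ set
\[
r_j=2^j,\qquad\tau_{jk}(t)=\max\{0,r_j-|t-kr_j|\},\qquad
I_{jk}=[(k-3)r_j,(k+3)r_j].
\]
Notice that $\sum_k\tau_{jk}=r_j$. Take the families $\xi_{jk}=\xi_{I_{jk}}$ to be
independent, and extend each by zero outside $\pi^{-1}(I_{jk})$. Define
\[
\Theta_j(t,x)=t+\frac12\sum_k\tau_{jk}(t)\,\xi_{jk}(x),\qquad t\in\R,\ x\in M .
\]
The sum is $2$-Lipschitz in $t$, so $\Theta_j(\cdot,x)$ is nondecreasing.
Moreover, $\E\,\Theta_j(t,x)=t$ and $|\Theta_j(t,x)-t|\le r_j/2$.

Fix a large integer $J$, and define random functions by
\[
h_{-J}=\pi,\qquad h_{j+1}(x)=\Theta_j(h_j(x),x)\quad\text{for }-J\le j<J .
\]
Then $|h_j-\pi|\le r_j/2$. Fix distinct $x,y\in M$, and write $d=d(x,y)$ and
$\Delta_j=h_j(x)-h_j(y)$. The sequence $\Delta_j$ is a martingale for the
filtration $\mathcal F_j$ generated by the $\xi_{ik}$ with $i<j$. In particular,
$\E|\Delta_j|$ is nondecreasing in $j$.

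\subsection{Upper bound}
With $t=h_j(x)$ and $t'=h_j(y)$, we have
\[
\Delta_{j+1}=\big[\Theta_j(t,y)-\Theta_j(t',y)\big]
+\frac12\sum_k\tau_{jk}(t)\big(\xi_{jk}(x)-\xi_{jk}(y)\big).
\]
By monotonicity, the bracket has the same weak sign as $\Delta_j$. Its conditional
mean given $\mathcal F_j$ is $\Delta_j$. Hence its absolute value has expectation
exactly $\E|\Delta_j|$.

The last term is always at most $r_j$ in absolute value. Suppose that $r_j\ge d$.
If $\tau_{jk}(t)\ne0$, then $|\pi(x)-kr_j|\le\frac32r_j$ and
$|\pi(y)-kr_j|\le\frac52r_j$. So both points lie in $\pi^{-1}(I_{jk})$. By (a),
the expected absolute value of the last term is then at most
$C_0r_j^{1-a}d^a$. Since $a>1$,
\[
\E|\Delta_J|\le d+\sum_{r_j<d}r_j+C_0\sum_{r_j\ge d}r_j^{1-a}d^a\le C(a,C_0)\,d .
\]

\subsection{Lower bound}
Choose $j$ with $6C_0r_j\le d<12C_0r_j$, and assume $J>|j|$. If
$|\pi(x)-\pi(y)|\ge r_j$, then $\E|\Delta_J|\ge|\Delta_{-J}|\ge r_j$.

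Otherwise, condition on $\mathcal F_j$ and take $t,t'$ as above. Then
\[
\Delta_{j+1}-\Delta_j=\frac12\sum_k\big(\tau_{jk}(t)\xi_{jk}(x)-\tau_{jk}(t')\xi_{jk}(y)\big)
\]
is a sum of independent terms of mean zero. By Jensen's inequality, its expected
absolute value is at least that of any one term. Pick $k$ with
$\tau_{jk}(t)\ge r_j/2$. Both points lie in $\pi^{-1}(I_{jk})$, and $I_{jk}$ has
length $6r_j$, so (b) applies. Since $\tau_{jk}$ is $1$-Lipschitz,
\[
\E\big[\,|\Delta_{j+1}-\Delta_j|\ \big|\ \mathcal F_j\big]
\ge\frac{r_j}{4C_0}-\frac12|\Delta_j| .
\]
Taking expectations gives
$2\E|\Delta_J|\ge r_j/(4C_0)-\frac12\E|\Delta_J|$. In both cases
\[
\E|\Delta_J|\ge\frac{r_j}{10C_0}\ge\frac{d}{120C_0^2}.
\]

Thus, for $J$ large, $x\mapsto h_J(x)$ embeds any given finite subset of $M$ into
$L^1$ with distortion depending only on $a$ and $C_0$. Lemma~\ref{lem:finite}
completes the proof of Theorem~\ref{thm:slab}. \qed

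\section{Examples}\label{sec:examples}

\subsection{Carnot groups}\label{ex:carnot}
Suppose that $V_1$ generates $\g$. For each hyperplane $W\subset V_1$, the algebra
$\g/\langle W\rangle$ is generated by one vector, so it is Abelian. Hence
$\langle W\rangle=W\oplus[\g,\g]$ and $\rr=[\g,\g]$.

\subsection{The first Heisenberg group}\label{ex:heis}
Let $[X,Y]=Z$, and let $A$ have eigenvalues $\alpha,\beta,\alpha+\beta$ on
$X,Y,Z$, where $1\le\alpha\le\beta$. In exponential coordinates,
\[
\|(x,y,z)\|\asymp|x|^{1/\alpha}+|y|^{1/\beta}+|z|^{1/(\alpha+\beta)} .
\]
Theorems~\ref{thm:class} and~\ref{thm:rnp} give three regimes. If $\alpha>1$, the
group embeds into a Euclidean space. If $\alpha=1<\beta$, it embeds into $L^1$ but
into no space with the Radon--Nikodym property. If $\alpha=\beta=1$, it does not
embed into $L^1$.

More generally, suppose that $\g$ has one-dimensional center. Every nonzero ideal
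contains the center. So $G$ embeds into $L^1$ if and only if $\dim V_1\le1$.

\subsection{An obstruction with Abelian first layer}
Let $[X_1,Y_1]=[X_2,Y_2]=Z$. Give weight $1$ to $X_1,X_2$, weight $\beta>1$ to
$Y_1,Y_2$, and weight $1+\beta$ to $Z$. The first layer generates a plane, so the
results on Carnot groups give no obstruction. However, $\rr=\R Z$, and the group
does not embed into $L^1$. It is a central quotient of the product of two
embeddable groups from Example~\ref{ex:heis}. Thus embeddability does not pass to
quotients.

\subsection{Embeddable groups with large first layer}
Let $[X_i,Y]=Z_i$ for $i=1,\dots,k$, with weights $1$, $\beta>1$ and $1+\beta$.
Then $\langle W\rangle=W\oplus[W,Y]$ for each hyperplane $W\subset V_1$. Hence
$\rr=\{0\}$, and the group embeds into $L^1$.

\section{When $A$-homogeneous distances embed into $L^1$}\label{sec:class}

We now prove Theorem~\ref{thm:class}. Conditions (i) and (iv) do not change when
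$A$ is replaced by the derivation $A'$ of Theorem~\ref{thm:LN}. So we keep
assuming that the spectrum is real in the first two subsections.

\subsection{Necessity of the algebraic condition}
Suppose that $\rr\ne\{0\}$, and fix $z\in\exp\rr$ with $z\neq e$. Let
$f:G\to L^1$ satisfy
\[
d(x,y)/D\le\|f(x)-f(y)\|_{L^1}\le d(x,y).
\]
By Lemma~\ref{lem:words} and Proposition~\ref{prop:main}, for every $\eta\in(0,1]$
there is $r>0$ with $r\|z\|/D\le C\eta r$. The constant $C$ does not depend on
$\eta$, so this is absurd. Hence (i) implies (iv).

\subsection{Construction of an embedding}

\begin{proposition}\label{prop:rank1}
If $\dim V_1=1$, then $(G,d)$ embeds into $L^1$.
\end{proposition}

\begin{proof}
Let $V_1=\R X$. Let $\pi:G\to\R$ be the homomorphism with kernel $\exp\n$ and
$\pi(\exp tX)=t$. It satisfies $\pi\circ\delta_\lambda=\lambda\pi$, so it is
Lipschitz. After rescaling $X$, it is $1$-Lipschitz. We check the hypotheses of
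Theorem~\ref{thm:slab}. By left translations and dilations, it is enough to treat
$I=[0,1]$.

Define $\sigma(x)=x\exp(-\pi(x)X)\in\exp\n$. Then $\|\sigma(x)\|\le C\|x\|$ for
all $x$. For $x,y\in\pi^{-1}(I)$ we have $d(x,\sigma(x))\le C$ and
\[
\sigma(x)^{-1}\sigma(y)=\exp(\pi(x)X)\,\sigma(x^{-1}y)\,\exp(-\pi(x)X).
\]
The operators $\Ad_{\exp tX}$ are bounded for $t\in[0,1]$. By the last estimate in
\eqref{eq:log},
\begin{equation}\label{eq:holder}
\big|\log\big(\sigma(x)^{-1}\sigma(y)\big)\big|\le C\,d(x,y)^a
\qquad\text{if }d(x,y)\le1 .
\end{equation}
Take independent uniform signs $\varepsilon_p$ for $p\in\mathcal N$, and set
\[
\xi_I(x)=\frac1\kappa\sum_{p\in\mathcal N}\varepsilon_p\,\psi_p(\sigma(x))\in[-1,1].
\]
Condition (a) follows from \eqref{eq:bump} and \eqref{eq:holder} when
$d(x,y)\le1$, and it is trivial otherwise.

If $d(x,y)$ is large enough, then $d(\sigma(x),\sigma(y))>4$. In that case there
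is $p$ with $\psi_p(\sigma(x))=1$ and $\psi_p(\sigma(y))=0$. Hence
$\E|\xi_I(x)-\xi_I(y)|\ge1/\kappa$, which is (b).
\end{proof}

Now assume $\rr=\{0\}$. If $V_1=\{0\}$, then $G$ embeds into a Euclidean space by
Theorem~\ref{thm:rnp}, whose proof is independent of this section.

Otherwise, since $\g$ is finite dimensional, there are hyperplanes
$W_1,\dots,W_l$ of $V_1$ with $\bigcap_i\langle W_i\rangle=\{0\}$. Each ideal
$\langle W_i\rangle$ is $A$-invariant and meets $V_1$ in $W_i$. By
Theorem~\ref{thm:LN}, the quotient $G_i=G/\exp\langle W_i\rangle$ has a distance
$d_i$ that is homogeneous for the induced derivation. Its first layer is
$V_1/W_i$, so it embeds into $L^1$ by Proposition~\ref{prop:rank1}.

The homomorphism $G\to\prod_iG_i$ is injective and commutes with the dilations.
The pull-back of $\sum_id_i$ is therefore an $A$-homogeneous distance on $G$, and
it embeds into $L^1$. By Theorem~\ref{thm:LN}, it is biLipschitz equivalent to
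$d$. Hence (iv) implies (i).

\subsection{Conclusion of the proof of Theorem~\ref{thm:class}}
In this subsection $A$ is arbitrary. Clearly (i) implies (ii), and (iii) implies
(i) by Theorem~\ref{thm:LN}.

Suppose that a set $E$ of positive measure embeds with distortion $D$. Haar
measure is doubling, so $E$ has a density point $x$. For every $p\in G$, the
distance from $x\delta_rp$ to $E$ is $o(r)$ as $r\to0$. So every finite subset of
$G$ embeds with distortion at most $2D$, and Lemma~\ref{lem:finite} gives (i).

Finally, let $f:G\to L^1$ be an embedding. The maps $s(x)=p\,\delta_\lambda x$
form a solvable group. Write $\lambda(s)$ for the dilation factor of $s$. This
group has a right-invariant mean $\mathfrak m$ on its bounded functions. Define
\[
d'(x,y)=\mathfrak m\Big(s\mapsto\frac{\|f(sx)-f(sy)\|_{L^1}}{\lambda(s)}\Big).
\]
Then $d'$ is comparable to $d$, and it is $A$-homogeneous by the invariance of
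$\mathfrak m$. On a finite set, the pseudodistances induced by maps to $L^1$ form
a closed convex cone, namely the cone generated by the cuts. The restriction of
$d'$ lies in this cone. Lemma~\ref{lem:finite} with $D=1$ gives (iii). \qed

\section{Distortion, differentiation and other targets}\label{sec:rest}

\subsection{Proof of Theorem~\ref{thm:dist}}\label{sec:dist}
Let $H$ be the nilpotent group, with a left-invariant Riemannian distance $d_H$.
Let $q:H\to M$ be a quasi-isometry with $q(e)=o$. Since $\mathfrak h$ is nilpotent
and not Abelian, there are $X',Y'\in\mathfrak h$ with
\[
Z'=[X',Y']\notin[\mathfrak h,[\mathfrak h,\mathfrak h]].
\]
By the standard distance estimates in nilpotent groups \cite{Gu}, we have
$d_H(e,\exp(r^2Z'))\ge cr$ for $r\ge1$.

Let $G$ and $z$ be as in Lemma~\ref{lem:free}, with the same step as $H$. The
homomorphism $\varphi:G\to H$ that sends $X,Y$ to $X',Y'$ is Lipschitz, and
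$\varphi(\delta_rz)=\exp(r^2Z')$. So $\Phi=q\circ\varphi$ satisfies
\[
d_M(\Phi(x),\Phi(y))\le C_2(d(x,y)+1),\qquad
d_M(\Phi(x),\Phi(x\delta_rz))\ge c'r
\]
for all $x,y$ and all large $r$.

For small $\eta$, take $T=1/\eta$ in Proposition~\ref{prop:main}. Then
$\log\rho\le C\eta^{-4}\log(1/\eta)$. If $C_3$ is large enough and
\[
\eta=C_3(\log\log R/\log R)^{1/4},
\]
then $C_2(\rho+1)\le R$ for all large $R$. In particular
$\Phi(B(\rho))\subset B_M(o,R)$.

Let $f:B_M(o,R)\to L^1$ be $1$-Lipschitz with $D$-Lipschitz inverse.
Proposition~\ref{prop:main}, applied to $f\circ\Phi/C_2$, gives $r\ge K$ with
$c'r/D\le C\eta r$. Thus $D\ge c''/\eta$, as claimed.

For the last statement, a finitely generated group of polynomial growth has a
torsion-free nilpotent subgroup of finite index \cite{Gr}. This subgroup is a
cocompact lattice in its Mal'cev completion. The completion is non-Abelian unless
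the group is virtually Abelian. \qed

\begin{remark}
Let $G$ be a Carnot group of step two with $[W,W]=V_2$ for every hyperplane
$W\subset V_1$. Examples are the real Heisenberg groups of dimension at least five
and the complex and quaternionic Heisenberg groups. By compactness, the maps
$\Lambda^2W\to V_2$ have uniformly bounded right inverses. So a fixed
$z\in\exp V_2$ is $(m,\eta,T)$-decomposable with $m$ and $T$ independent of
$\eta$. Now $\log\rho\le C\eta^{-2}\log(1/\eta)$. The same proof gives the lower
bound $c\,(\log R/\log\log R)^{1/2}$ for spaces quasi-isometric to $G$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:diff}}\label{sec:diff}
Let $\mathcal D_N$ be the set of dyadic subintervals of $[0,1]$ of length
$2^{-N}$. For a dyadic interval $I$, the real function $f^I(x)=\int_If(x)$ is
Lipschitz. By Pansu's theorem \cite{Pa}, at almost every $x$ all these functions
satisfy
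\begin{equation}\label{eq:pansu}
f^I(x\delta_rp)=f^I(x)+r\langle\nabla f^I(x),\pi(p)\rangle+o(r)\qquad\forall p\in G.
\end{equation}
At such points define, for $v\in V_1$,
\[
\mu_I(x,v)=\lim_{N\to\infty}\sum_{\substack{J\in\mathcal D_N\\J\subset I}}|\langle\nabla f^J(x),v\rangle|,
\qquad
S_I(x)=\lim_{N\to\infty}\sum_{\substack{J\in\mathcal D_N\\J\subset I}}|\nabla f^J(x)| .
\]
Both sequences are nondecreasing. They are bounded by $C|v|$ and $C$, because $f$
is Lipschitz. Each $\mu_I(x,\cdot)$ is a seminorm, and
$\mu_I(x,v)\le S_I(x)|v|$. We set $|v|_x=\mu_{[0,1]}(x,v)$.

For $h\in L^1$, the norm $\|h\|_{L^1(I)}$ is the increasing limit of the sums
$\sum_{J\subset I}|\int_Jh|$ over $J\in\mathcal D_N$. By \eqref{eq:pansu}, the
lower limit in the theorem is therefore at least $|\pi(p)-\pi(q)|_x$. Integrating
each $f^J$ along a line, we also get, for each $v$ and almost every $y$,
\begin{equation}\label{eq:line}
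\|f(y\exp v)-f(y)\|_{L^1(I)}\le\int_0^1\mu_I(y\exp tv,v)\dd t .
\end{equation}

Let $x$ satisfy \eqref{eq:pansu} and be a Lebesgue point of $\mu_I(\cdot,v)$ for
all dyadic $I$ and all $v$ in a countable dense set. The functions $\mu_I$ are
uniformly Lipschitz in $v$, so $x$ is a Lebesgue point for every $v$. We claim
that
\begin{equation}\label{eq:segment}
\limsup_{r\to0}\frac{\|f(x\delta_r(p\exp v))-f(x\delta_rp)\|_{L^1(I)}}r\le\mu_I(x,v)
\qquad\forall p\in G,\ \forall v\in V_1 .
\end{equation}
Indeed, apply \eqref{eq:line} to $rv$ and $y=x\delta_rp'$, divide by $r$, and
average over $p'\in B(p,\epsilon)$. The right side tends to $\mu_I(x,v)$ as
$r\to0$. On the left side, replacing $p'$ with $p$ makes an error that tends to
zero with $\epsilon$, uniformly in $r$. This proves the claim.

We can write $q=p\exp(v)z$ with $v=\pi(q)-\pi(p)$ and $z\in[G,G]$. By
\eqref{eq:segment}, it remains to prove that
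\[
\ell:=\limsup_{r\to0}\frac{\|f(x\delta_r(p'z))-f(x\delta_rp')\|_{L^1}}r=0
\qquad\forall p'\in G .
\]
Fix $\eta\in(0,1]$. By Example~\ref{ex:carnot} and Lemma~\ref{lem:words}, $z$ is
$(m,\eta,T)$-decomposable for some $T$. Fix $N$. For $I\in\mathcal D_N$, choose a
unit vector $\nu_I$ with $\nabla f^I(x)=|\nabla f^I(x)|\nu_I$, and a word for $z$
adapted to $\nu_I^\perp$. We estimate the norm in $L^1(I)$ along this word.

For a tangent letter $\exp w$, we sum \eqref{eq:excess} with $\xi=\nabla f^J(x)$
over the dyadic intervals $J\subset I$ of one generation. Since
$\sum_J\nabla f^J=\nabla f^I$, we get
\[
\mu_I(x,w)\le\eta S_I(x)+\frac{T^2}\eta\big(S_I(x)-|\nabla f^I(x)|\big).
\]
A short letter is a finite product of elements $\exp v_k$ with $v_k\in V_1$ and
$\sum_k|v_k|\le C\eta$, see \cite[Lemma~1.40]{FS}. By \eqref{eq:segment}, it
contributes at most $C\eta S_I(x)$.

Put $S=S_{[0,1]}(x)=\sum_{I\in\mathcal D_N}S_I(x)$. Summing over the letters and
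over $I\in\mathcal D_N$, we obtain
\[
\ell\le Cm\Big(\eta S+\frac{T^2}\eta\Big(S-\sum_{I\in\mathcal D_N}|\nabla f^I(x)|\Big)\Big).
\]
We let $N\to\infty$ and then $\eta\to0$, and conclude that $\ell=0$. \qed

\subsection{Proof of Theorem~\ref{thm:rnp}}\label{sec:rnp}
Suppose that $V_1$ is central. Then $G$ is the direct product of $\exp V_1$ and
$N=\exp\n$. The derivation $A/a$ of $\n$ has all eigenvalues larger than $1$. By
Theorem~\ref{thm:LN}, there is an $(A/a)$-homogeneous distance $d_N$ on $N$. This
distance is doubling, so $(N,d_N^{1/a})$ embeds into a Euclidean space by
Assouad's theorem \cite{As}. The sum of $d_N^{1/a}$ and a norm on $V_1$ is
$A$-homogeneous, hence equivalent to $d$. So (iii) implies (i). Clearly (i)
implies (ii).

Now let $f$ be an embedding of distortion $D$ into a space with the
Radon--Nikodym property, and let $v\in V_1$. The curves $t\mapsto f(x\exp tv)$ are
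Lipschitz, so they are the integrals of their derivatives. By Fubini's theorem,
the derivative $vf$ exists almost everywhere on $G$. It is bounded and strongly
measurable. After a left translation, we may assume that $e$ is a Lebesgue point
of $vf$, with value $b$.

Set $f_r=r^{-1}f\circ\delta_r$. Then $vf_r\to b$ in $L^1_{\mathrm{loc}}$ as
$r\to0$. For fixed $t$, the functions
\[
x\mapsto\|f_r(x\exp tv)-f_r(x)-tb\|
\]
therefore tend to zero in $L^1_{\mathrm{loc}}$. They are equicontinuous on compact
sets, so they tend to zero pointwise. Using this at $x=e$ and $x=y$, we get
\[
\|\exp(-tv)\,y\exp(tv)\|=d(\exp tv,\,y\exp tv)\le D\|y\|\qquad\forall t\in\R .
\]
The polynomial curve $t\mapsto\Ad_{\exp(-tv)}\log y$ is thus bounded, hence
constant. So $[v,\log y]=0$ for every $y$, and (ii) implies (iii). \qed

\subsection{Proof of Corollary~\ref{cor:tan}}
Each finite subset of a tangent of $M$ is a limit of rescaled finite subsets of
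$M$. If $M$ embeds into $L^1$, then so does every tangent, by
Lemma~\ref{lem:finite}. By \cite[Theorem~1.6]{LN}, almost every tangent is a Lie
group with an $A$-homogeneous distance, and Theorem~\ref{thm:class} applies to it.
\qed

\end{document}
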